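\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\begin{document}
\title{Cyclic coloring of plane graphs with large faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Let $G$ be a plane graph with at most $\Delta$ vertices on each face.
Borodin conjectured in 1984 that the vertices of $G$ can be colored with $\lfloor 3\Delta/2\rfloor$ colors
so that no color is repeated on a face.
This was known for $\Delta\in\{3,4,6\}$ and up to a factor of $1+o(1)$.
We prove the conjecture for all sufficiently large $\Delta$, on every fixed surface.
For list colorings, we obtain the same bound up to an additive constant.
\end{abstract}

\section{Introduction}

This paper concerns colorings of embedded graphs in which each face is rainbow.
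Let $G$ be a graph embedded in a surface.
The {\em size} of a face is the number of vertices incident with it.
A vertex coloring of $G$ is {\em cyclic} if any two vertices incident with a common face have different colors.
The notion goes back to Ore and Plummer~\cite{op},
who showed that $2\Delta$ colors suffice for plane graphs with faces of size at most $\Delta$.

For a lower bound, take the triangular prism and
replace the three edges joining its triangles by paths
with $\lfloor\Delta/2\rfloor$, $\lfloor\Delta/2\rfloor$ and $\lceil\Delta/2\rceil$ vertices, where $\Delta\ge 4$.
Every face has size at most $\Delta$, and any two of the $\lfloor 3\Delta/2\rfloor$ vertices share a face.
Borodin~\cite{borodin} (see also~\cite{jt}) conjectured that no plane graph needs more colors.

\begin{conjecture}[Cyclic Coloring Conjecture]
\label{conj}
Let $\Delta\ge 3$. Every plane graph with faces of size at most $\Delta$
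has a cyclic coloring with $\lfloor 3\Delta/2\rfloor$ colors.
\end{conjecture}

For $\Delta=3$, this is the Four Color Theorem.
Borodin~\cite{borodin} settled $\Delta=4$, and Hebdige and Kr\'al'~\cite{hk} settled $\Delta=6$.
To the best of our knowledge, no other case has been proved.
The general bound was lowered to $\lfloor 9\Delta/5\rfloor$ by Borodin, Sanders and Zhao~\cite{bsz} and
to $\lceil 5\Delta/3\rceil$ by Sanders and Zhao~\cite{sz}.
Amini, Esperet and van den Heuvel~\cite{aeh} proved that $(3/2+o(1))\Delta$ colors suffice,
even for list colorings and on any fixed surface.
We remove the error term.

\begin{theorem}
\label{thm-main}
For every surface $\Sigma$, there are integers $\Delta_0$ and $C$ such that the following holds for all $\Delta\ge\Delta_0$.
Every graph embedded in $\Sigma$ with faces of size at most $\Delta$
has a cyclic coloring with $\lfloor 3\Delta/2\rfloor$ colors.
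It also has a cyclic coloring from any lists of $\lfloor 3\Delta/2\rfloor+C$ colors.
\end{theorem}

Thus Conjecture~\ref{conj} holds for all but finitely many $\Delta$, and
$3\Delta/2+O(1)$ colors suffice for all $\Delta$, even from lists.
Our $\Delta_0$ is very large, and the proof does not settle the remaining values of $\Delta$.

It is convenient to forget the edges of the graph.
A {\em system in $\Sigma$} is a simple bipartite graph that embeds in $\Sigma$;
the vertices of one part are called {\em points} and those of the other part {\em cells}.
A cell {\em contains} the points adjacent to it, and its {\em size} is their number.
A {\em coloring} of a system assigns colors to the points so that no color is repeated in a cell.
The vertex-face incidence graph of a graph embedded in $\Sigma$ is a system in $\Sigma$.
Theorem~\ref{thm-main} therefore follows from the next statement, which is the one that we prove.

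\begin{theorem}
\label{thm-system}
For every surface $\Sigma$, there are integers $\Delta_0$ and $C$ such that the following holds for all $\Delta\ge\Delta_0$.
Every system in $\Sigma$ with cells of size at most $\Delta$
has a coloring with $\lfloor 3\Delta/2\rfloor$ colors, and
a coloring from any lists of $\lfloor 3\Delta/2\rfloor+C$ colors.
\end{theorem}

If each point lies in exactly two cells, then a system is a multigraph on the cells, and
the first bound is Shannon's theorem~\cite{shannon} on edge-colorings.
Our argument resembles the proof by Dvo\v{r}\'ak, Kawarabayashi and Kr\'al'~\cite{dkk}, which builds on work of Guenin,
that $6$-regular plane multigraphs with no odd cut of size less than six are $6$-edge-colorable.
There, the tight odd cuts are eliminated first by a direct coloring argument.
Every remaining non-trivial odd cut then has a surplus, which pays for a perturbation of the graph, and
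Euler's formula is applied to the faces and to the bundles of parallel edges, called multigons.
We also eliminate the (nearly) tight odd sets first; they turn out to be triples of cells.
The surplus of the other odd sets then pays for the points that lie in more than two cells.
The swaps and mates of~\cite{dkk} are not needed here.

We rely on an idea of Havet, van den Heuvel, McDiarmid and Reed~\cite{hhmr},
which is the basis of the asymptotic result in~\cite{aeh}:
uncolor a dense submultigraph and recolor it by a theorem of Kahn~\cite{kahn}.
Kahn's theorem needs a surplus linear in $\Delta$ in each inequality defining the matching polytope.
In~\cite{aeh,hhmr}, it comes from $\varepsilon\Delta$ additional colors.
We show that the submultigraph can be chosen so that the surplus is there without them.

\section{Notation}

Fix a surface $\Sigma$ of Euler genus $\gamma$ and set $\kappa=\gamma+1$.
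Euler's formula is used through the following standard bounds.

\begin{proposition}
\label{prop-euler}
A simple graph with $n$ vertices that embeds in $\Sigma$ has at most $3\kappa n$ edges.
If it is bipartite with parts $P$ and $Q$ and each vertex of $P$ has degree at least three,
then $|P|\le 2\kappa|Q|$ and the graph has at most $6\kappa|Q|$ edges.
\end{proposition}

\begin{proof}
For $n\ge 3$, there are at most $3(n-2+\gamma)$ edges, and at most $2(n-2+\gamma)$ in the bipartite case.
The latter gives $\sum_{p\in P}(\deg p-2)\le 2\kappa|Q|$.
It remains to note that $1\le\deg p-2$ and $\deg p\le 3(\deg p-2)$ for $p\in P$.
\end{proof}

The next theorem comes from the work of Kahn~\cite{kahn}.
It is stated for lists of different sizes in~\cite{aeh},
with the last two conditions written as membership in $(1-\delta)$ times the matching polytope.
The two formulations are equivalent by Edmonds' theorem~\cite{edmonds}.

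\begin{theorem}
\label{thm-kahn}
For all $0<\delta<1$ and $\nu>0$, there is $\Delta_1(\delta,\nu)$ such that the following holds for $\Delta\ge\Delta_1(\delta,\nu)$.
Let $H$ be a loopless multigraph with maximum degree at most $\Delta$, and
let each edge $e$ have a list $L(e)$ of at least $\nu\Delta$ colors. Suppose that
\begin{itemize}
\item for each vertex $u$, the sum of $1/|L(e)|$ over the edges incident with $u$ is at most $1-\delta$, and
\item for each odd set $Z$ of at least three vertices, the sum of $1/|L(e)|$ over the edges with both ends in $Z$
is at most $(1-\delta)(|Z|-1)/2$.
\end{itemize}
Then $H$ has a proper edge-coloring from the lists.
\end{theorem}

We now fix the constants. Choose an integer $N_0$ with
\begin{equation}
\sum_{N=4500}^{N_0}\frac{1}{1600N}>6\kappa,\label{eq-N0}
\end{equation}
and set $D=672\kappa^3$, $C=2400DN_0$ and $\delta=3/(100N_0)$.
Let $\Delta_0$ be an integer greater than each of $2D^2+2$, $400DN_0$ and $\Delta_1(\delta,1/4)$.
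Fix $\Delta\ge\Delta_0$ and write $K=\lfloor 3\Delta/2\rfloor$.

The two assertions of Theorem~\ref{thm-system} are proved together.
In the {\em ordinary case}, every point has the list $\{1,\ldots,K\}$.
In the {\em list case}, every point has an arbitrary list of $K+C$ colors.
In either case, a {\em minimal counterexample} is a system in $\Sigma$, together with such lists, such that
\begin{itemize}
\item each cell has size at most $\Delta$,
\item there is no coloring from the lists, and
\item the total number of points and cells is as small as possible under these two conditions.
\end{itemize}
From now on, we work with a fixed minimal counterexample and aim for a contradiction.

Two distinct points {\em conflict} if some cell contains both.
The {\em degree} of a point is the number of cells containing it.
A point of degree two is a {\em link}, and a point of degree at least three is a {\em joint}.
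The size of a cell $u$ is denoted by $s(u)$, and the number of joints in $u$ by $b(u)$.

Let $V$ be the set of cells that contain a link, and
let $H$ be the multigraph on $V$ in which each link is an edge joining its two cells.
Note that $H$ embeds in $\Sigma$.
The {\em multigon} $uv$ is the set of links joining $u$ and $v$, and its {\em order} $m(uv)$ is their number (possibly zero).
For $Z\subseteq V$, let $e(Z)$ be the number of links with both ends in $Z$.
A set $Z$ of three cells of $V$ is a {\em crowded triple} if $e(Z)>1.49\Delta$.

\section{Structure of a minimal counterexample}

We first bound the orders of multigons and deal with crowded triples.
We then show that joints are rare, and use this to select the part of $H$ that will be recolored.

\subsection{Multigons}

We begin with two immediate consequences of minimality.

\begin{lemma}
\label{lm-basic}
Each point conflicts with at least $K$ points; in particular, it is a link or a joint.
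Each cell contains two points that lie together in no other cell.
\end{lemma}

\begin{proof}
A point with fewer than $K$ conflicts could be deleted and colored last.
A point of degree at most one has fewer than $\Delta\le K$ conflicts.
If a cell has no pair of points as in the statement, then deleting the cell does not change which points conflict.
\end{proof}

\begin{lemma}
\label{lm-multigon}
Every multigon has order less than $\Delta/2$, and every cell of $V$ has size greater than $\Delta/2$.
\end{lemma}

\begin{proof}
A link joining $u$ and $v$ has at most $s(u)+s(v)-m(uv)-1$ conflicts,
and this number is at least $K$ by Lemma~\ref{lm-basic}.
Hence $m(uv)\le 2\Delta-1-K<\Delta/2$ and $s(u)\ge K-\Delta+2>\Delta/2$.
\end{proof}

\subsection{Odd sets of size three}

The two cases of Theorem~\ref{thm-system} are treated differently only in this subsection.
Observe that the links with both ends in a triple of cells pairwise conflict.

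\begin{lemma}
\label{lm-triple}
In the ordinary case, there is no crowded triple.
\end{lemma}

\begin{proof}
Let $Z=\{u_1,u_2,u_3\}$ be a crowded triple.
Delete the $e(Z)$ links with both ends in $Z$, and color the rest of the system by minimality.
Let $o_i$ be the number of points remaining in $u_i$, and let $B_i$ be the set of their colors.
By Lemma~\ref{lm-multigon}, more than $e(Z)-\Delta/2>\Delta/2$ points of $u_i$ were deleted.
So $o_i\le\lfloor\Delta/2\rfloor=K-\Delta$.

The colors available for a link joining $u_i$ and $u_j$ are those outside $B_i\cup B_j$.
We verify Hall's condition for a non-empty set $Q$ of deleted links.
If $Q$ meets at most two of the three multigons, then all its links lie in one cell $u_i$.
Take a link of $Q$, joining $u_i$ and $u_j$.
The number of colors available for it is at least $K-o_i-o_j\ge\Delta-o_i\ge|Q|$.

Suppose that $Q$ meets all three multigons, and let $\beta$ be the number of colors available for no link of $Q$.
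Each such color lies in at least two of $B_1$, $B_2$ and $B_3$, so $2\beta\le o_1+o_2+o_3$.
Since $2e(Z)+o_1+o_2+o_3\le 3\Delta$, the integer $e(Z)+\beta$ is at most $K$.
Thus $K-\beta\ge|Q|$.
By Hall's theorem, the coloring extends to the deleted links, a contradiction.
\end{proof}

For lists, we get a weaker conclusion, which will be enough.

\begin{lemma}
\label{lm-triple-list}
In the list case, every crowded triple includes a cell $u$ with $b(u)>C/3$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is a crowded triple and $b(u)\le C/3$ for each $u\in Z$.
Call a link {\em inner} if both its ends are in $Z$, and {\em outer} if exactly one is.
Let $t$ and $r$ be the numbers of inner and outer links, respectively.
As $2t+r\le 3\Delta$, we have $t\le K$ and $r<\Delta/50$.

Delete the inner and outer links, and color the rest of the system by minimality.
Only joints remain in the cells of $Z$.
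Hence each inner link $p$ has at least $K$ available colors; let $L(p)$ be a set of exactly $K$ of them.
Each outer link has at least $K-\Delta\ge 2r$ available colors.
We will give pairwise distinct colors to the outer links.

Assume first that $\left|\bigcup_{p\in Q}L(p)\right|\ge K+r$ for every set $Q$ of more than $K-r$ inner links.
Color the outer links with any distinct available colors, and remove these $r$ colors from all the sets $L(p)$.
Each set keeps at least $K-r$ colors, and the union of more than $K-r$ sets keeps at least $K\ge t$ colors.
Hall's theorem then extends the coloring to the inner links.

So there is a set $Q$ of more than $K-r$ inner links such that $U=\bigcup_{p\in Q}L(p)$ has fewer than $K+r$ colors.
Fewer than $r$ inner links are outside $Q$.
By Lemma~\ref{lm-multigon}, each of the three multigons in $Z$ has order greater than $0.49\Delta$,
so each contains at least $r$ links of $Q$.
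We can therefore assign to each outer link $p$ its own link $p^*\in Q$
joining the two cells of $Z$ that do not contain $p$.
The links $p$ and $p^*$ do not conflict.
Since $|U\setminus L(p^*)|<r$, we can color the outer links with distinct available colors so that
the color of each $p$ is not in $U\setminus L(p^*)$.
Whenever the color of $p$ is in $U$, give it to $p^*$ as well.

Next color the inner links outside $Q$ greedily; each has to avoid at most $2r<K$ colors.
Finally, color the remaining links of $Q$ greedily.
This is possible because every color of $U$ used on an outer link is also used on an inner link,
so at most $t-1<K$ colors of $U$ are ever forbidden.
In both situations we have colored the whole system, a contradiction.
\end{proof}

\subsection{Number of joints}

The next lemma says that an average cell of $V$ consists of links, apart from a bounded number of points.

\begin{lemma}
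\label{lm-joints}
The set $V$ is non-empty, and $\sum_{u\in V}b(u)\le D|V|/2$.
\end{lemma}

\begin{proof}
Let $F$ be the set of all cells; it is non-empty by Lemma~\ref{lm-basic}.
Proposition~\ref{prop-euler}, applied to the joints and the cells, gives
\begin{equation}
\sum_{u\in F}b(u)\le 6\kappa|F|.\label{eq-joints}
\end{equation}
Call a cell or a point {\em heavy} if it has at least $D$ neighbors in the system, and {\em light} otherwise.
Let $h$ be the total number of heavy cells and heavy points.
Heavy points are joints, and cells outside $V$ contain only joints.
So (\ref{eq-joints}) implies that
\begin{equation}
h\le|V|+12\kappa|F|/D.\label{eq-heavy}
\end{equation}
Each light point lies in at least two heavy cells,
as otherwise it would have at most $\Delta+D^2<K$ conflicts.

For each light cell, fix a pair of its points that lie together in no other cell (Lemma~\ref{lm-basic}).
Let $P$ be the set of light points that occur in these pairs.
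The pairs are distinct, and they are the edges of a simple graph embedded in $\Sigma$ with at most $|P|+h$ vertices.
Hence there are at most $3\kappa(|P|+h)$ light cells.

We now bound $|P|$.
For each $p\in P$, choose a light cell $f(p)$ whose pair includes $p$, and
call the other point of that pair the {\em partner} of $p$.
Given $P'\subseteq P$, say that $p\in P'$ is {\em good} if its partner is not in $P'$.
For a uniformly random $P'$, each point of $P$ is good with probability at least $1/4$.
Fix $P'$ with at least $|P|/4$ good points.
The cells $f(p)$ of the good points $p$ are distinct.
Contract $f(p)$ into $p$ for each good $p$, and
contract each point of $P\setminus P'$ into one of the heavy cells containing it.

In the resulting minor, each good point $p$ has at least three heavy neighbors.
Two of them are heavy cells containing $p$.
The third is either the partner of $p$, if the partner is heavy, or the heavy cell into which the partner was contracted.
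That cell does not contain $p$, because $f(p)$ is the only cell containing both $p$ and its partner.
Proposition~\ref{prop-euler} now yields $|P|/4\le 2\kappa h$.

Consequently, $|F|\le h+3\kappa(8\kappa+1)h\le 28\kappa^2h$.
By (\ref{eq-heavy}) and the choice of $D$, we get $|F|\le 28\kappa^2|V|+|F|/2$, that is, $|F|\le 56\kappa^2|V|$.
So $V$ is non-empty, and (\ref{eq-joints}) gives the required bound.
\end{proof}

\subsection{Existence of a core}

We next discard the cells with many neighbors in $H$.
The threshold must be chosen so that this costs very little compared with the reciprocal of the threshold.

\begin{lemma}
\label{lm-scale}
There are an integer $N$ with $4500\le N\le N_0$ and a set $V'\subseteq V$ such that
$|V\setminus V'|\le|V|/(800N)$,
each cell of $V'$ has at most $N$ neighbors in $H$, and
$V'$ includes no crowded triple.
\end{lemma}

\begin{proof}
Let $n_j$ be the number of cells with more than $j$ neighbors in $H$.
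Proposition~\ref{prop-euler}, applied to the simple graph underlying $H$, gives $\sum_{j\ge 1}n_j\le 6\kappa|V|$.
By (\ref{eq-N0}), some $N$ with $4500\le N\le N_0$ satisfies $n_N\le|V|/(1600N)$.
By Lemma~\ref{lm-joints}, at most $3D|V|/(2C)=|V|/(1600N_0)$ cells $u\in V$ have $b(u)>C/3$.
Obtain $V'$ from $V$ by removing the cells of both kinds.
Lemmas~\ref{lm-triple} and~\ref{lm-triple-list} show that no crowded triple remains.
\end{proof}

Fix such $N$ and $V'$, and set
$$\eta=\frac{\Delta}{400N}\qquad\mbox{and}\qquad A=\frac{\Delta}{2}+\eta.$$
The choice of $\Delta_0$ ensures that $\eta>D$.
For $X\subseteq V'$, define
$$\psi(X)=e(X)-\sum_{u\in X}\left(\frac{s(u)}{2}-\eta\right).$$
The {\em core} is a fixed set $W\subseteq V'$ with $\psi(W)$ as large as possible.
For $u\in W$, let $d(u)$ be the degree of $u$ in $H[W]$.
We measure degrees and orders in units of $A$: for $u,v\in W$ and $Z\subseteq W$, let
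$$y(u)=\frac{d(u)-s(u)/2+\eta}{A},\qquad \mu(uv)=\frac{m(uv)}{A},\qquad \mu(Z)=\frac{e(Z)}{A}.$$

\begin{lemma}
\label{lm-core}
The multigraph $H[W]$ has at least one edge, and the following holds.
\begin{itemize}
\item[(a)] $\mu(Z)\le\sum_{u\in Z}y(u)$ for every $Z\subseteq W$.
\item[(b)] $0\le y(u)\le 1$ and $\sum_{v\in W\setminus\{u\}}\mu(uv)\le 1+y(u)$ for every $u\in W$.
\item[(c)] $\mu(Z)\le 2.98$ for every set $Z$ of three cells of $W$.
\item[(d)] For all $u,v\in W$,
$$K-\bigl(s(u)-d(u)\bigr)-\bigl(s(v)-d(v)\bigr)\ge\left(1-\frac{1}{50N}\right)A\bigl(1+y(u)+y(v)\bigr).$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $2e(V)=\sum_{u\in V}(s(u)-b(u))$ and $e(V')\ge e(V)-\Delta|V\setminus V'|$.
Also, $|V'|\ge 3|V|/4$.
Using Lemmas~\ref{lm-joints} and~\ref{lm-scale}, we obtain
\begin{align*}
\psi(V')&\ge\eta|V'|-\Delta|V\setminus V'|-\frac12\sum_{u\in V}b(u)\\
&\ge\left(\frac{3\eta}{4}-\frac{\eta}{2}-\frac{D}{4}\right)|V|>0.
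\end{align*}
So $\psi(W)>0$.
Since $s(u)/2>\Delta/4>\eta$ for all $u\in V$ by Lemma~\ref{lm-multigon}, it follows that $e(W)>0$.

Exactly $\sum_{u\in Z}d(u)-e(Z)$ edges of $H[W]$ have an end in $Z$. Therefore
$$0\le\psi(W)-\psi(W\setminus Z)=A\sum_{u\in Z}y(u)-e(Z),$$
which is (a).
Taking $Z=\{u\}$ gives $y(u)\ge 0$.
The inequalities $d(u)\le s(u)\le\Delta$ give $Ay(u)\le s(u)/2+\eta\le A$ and
$d(u)=s(u)/2-\eta+Ay(u)\le A+Ay(u)$.
This proves (b).
Part (c) holds because $W$ includes no crowded triple and $\Delta\le 2A$.

For (d), note that $s(u)-d(u)=s(u)/2+\eta-Ay(u)\le A-Ay(u)$, and likewise for $v$.
Moreover, $K\ge(3\Delta-1)/2\ge 3A-4\eta$.
Hence the left side of (d) is at least $A(1+y(u)+y(v))-4\eta$.
As $4\eta\le A/(50N)$, part (d) follows.
\end{proof}

\section{Discharging phase}

\subsection{Discharging rules}

Assign to each link of $H[W]$ joining $u$ and $v$ the charge $1/\bigl(A(1+y(u)+y(v))\bigr)$.
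By Lemma~\ref{lm-core}(d), this is nearly an upper bound on the reciprocal of
the number of colors that will be available for the link.
The charge of the multigon $uv$ is then
$$q(uv)=\frac{\mu(uv)}{1+y(u)+y(v)}.$$
For $Z\subseteq W$, let $q(Z)$ be the total charge of the multigons with both ends in $Z$.
Our aim is to show that the charge satisfies all the inequalities of Theorem~\ref{thm-kahn} with room to spare.

By Lemma~\ref{lm-core}(a) and the max-flow min-cut theorem,
each number $\mu(uv)$ can be divided between $u$ and $v$ so that each cell $u$ gets at most $y(u)$ in total.
That is, there are non-negative numbers $\mu(u,v)$ for distinct $u,v\in W$ such that
\begin{equation}
\mu(u,v)+\mu(v,u)=\mu(uv)\qquad\mbox{and}\qquad\sum_{v\in W\setminus\{u\}}\mu(u,v)\le y(u).\label{eq-orient}
\end{equation}
Each multigon $uv$ of $H[W]$ sends charge to its two ends by the following rules,
applied to both ordered pairs $(u,v)$ and $(v,u)$.
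\begin{description}
\item[Rule RT] The tail $u$ of the pair $(u,v)$ receives $\dfrac{\mu(u,v)}{4(y(u)+1/3)}$.
\item[Rule RH] The head $v$ of the pair $(u,v)$ receives $\dfrac{\mu(u,v)}{4(y(v)+2/3)}$.
\end{description}
Since $1/(a+a')\le 1/(4a)+1/(4a')$ for positive $a$ and $a'$,
the multigon $uv$ sends out at least $q(uv)$ in total.
The rules handle odd sets of size at least five.
Single cells and triples need direct estimates, and we give these first.

\subsection{Charge at a single cell}

\begin{lemma}
\label{lm-star}
Let $u\in W$, let $n\ge 1$, and let $S$ be a set of at most $n$ cells of $W\setminus\{u\}$. Then
$$\sum_{v\in S}q(uv)\le 1-\frac{1}{20n}.$$
\end{lemma}

\begin{proof}
Set $R=1+y(u)$ and $t=1/(2n)$; note that $R\le 2$ and $t\le 1/2$.
Let $S_0$ consist of the cells $v\in S$ with $y(v)<t$, and let $a=\sum_{v\in S_0}\mu(uv)$.
Lemma~\ref{lm-core}(a), applied to $S_0\cup\{u\}$, gives $a\le y(u)+1/2=R-1/2$.
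By Lemma~\ref{lm-core}(b), the sum of $\mu(uv)$ over $v\in S\setminus S_0$ is at most $R-a$. Hence
$$\sum_{v\in S}q(uv)\le\frac{a}{R}+\frac{R-a}{R+t}
\le\frac{R-1/2}{R}+\frac{1/2}{R+t}=1-\frac{t}{2R(R+t)}\le 1-\frac{t}{10}.$$
\end{proof}

\subsection{Charge of triples}

\begin{lemma}
\label{lm-final-triple}
Every set $Z$ of three cells of $W$ satisfies $q(Z)\le 1-1/90000$.
\end{lemma}

\begin{proof}
Write $Z=\{u,v,w\}$, where $u$ has the smallest value of $y$, and let $M=\mu(Z)$.
Recall that $M\le 2.98$ by Lemma~\ref{lm-core}(c).

If $y(u)\ge 0.995$, then the denominators in $q(uv)$, $q(uw)$ and $q(vw)$ are all at least $2.99$,
so $q(Z)\le 298/299$.
If $\mu(vw)\le 1/50$, then Lemma~\ref{lm-star} with $n=2$ gives $q(Z)\le 1-1/40+1/50=1-1/200$.

We may thus assume that $y(u)<0.995$ and $\mu(vw)>1/50$.
By Lemma~\ref{lm-core}(a) and (b), we have $M\le y(u)+y(v)+y(w)$, and each summand is at most one.
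Hence the denominators in $q(uv)$ and $q(uw)$ are at least $M$, and
the denominator in $q(vw)$ is at least $M+1-y(u)>M+0.005$. Therefore
$$q(Z)\le\frac{M-\mu(vw)}{M}+\frac{\mu(vw)}{M+0.005}
=1-\frac{0.005\,\mu(vw)}{M(M+0.005)}\le 1-\frac{1}{200\cdot 50\cdot 9}.$$
\end{proof}

\subsection{Charge of larger sets}

\begin{lemma}
\label{lm-final-large}
Every set $Z\subseteq W$ with $|Z|\ge 5$ satisfies $q(Z)\le\frac{31}{32}\cdot\frac{|Z|-1}{2}$.
\end{lemma}

\begin{proof}
Consider a cell $u\in W$, and write $y=y(u)$ and $a=\sum_{v}\mu(u,v)$.
By (\ref{eq-orient}) and Lemma~\ref{lm-core}(b), we have $a\le y$ and $\sum_v\mu(v,u)\le 1+y-a$.
So the charge that $u$ receives by Rules RT and RH is at most
$$\frac14\left(\frac{a}{y+1/3}+\frac{1+y-a}{y+2/3}\right)
\le\frac14\left(\frac{y}{y+1/3}+\frac{1}{y+2/3}\right)
=\frac14\left(1+\frac{2t-1}{t(t+1)}\right),$$
where $t=3y+1$.
The polynomial $11t^2-29t+20$ has no real root, and hence $(2t-1)/(t(t+1))\le 11/20$.
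Thus every cell receives at most $31/80$.

Each multigon with both ends in $Z$ sends at least its charge to the cells of $Z$.
Since $|Z|\le\frac54(|Z|-1)$, we conclude that $q(Z)\le\frac{31}{80}|Z|\le\frac{31}{64}(|Z|-1)$.
\end{proof}

\subsection{Finale}

Delete from the minimal counterexample all the links that are edges of $H[W]$.
At least one link is deleted by Lemma~\ref{lm-core}, so the rest of the system can be colored from its lists.
For a deleted link $p$ joining $u$ and $v$,
let $L(p)$ consist of the colors in its list that appear on no remaining point of $u$ or $v$.
These cells have $s(u)-d(u)$ and $s(v)-d(v)$ remaining points, respectively.
Lemma~\ref{lm-core}(d) shows that $|L(p)|\ge\Delta/4$, and that
$1/|L(p)|$ is at most the charge of $p$ divided by $1-1/(50N)$.

Each cell of $W$ has at most $N$ neighbors in $H$, and $1/(20N)\le 1/90000$.
By Lemmas~\ref{lm-star}, \ref{lm-final-triple} and~\ref{lm-final-large},
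the total charge of the links at any cell of $W$ is at most $1-1/(20N)$, and
each odd set $Z\subseteq W$ with $|Z|\ge 3$ satisfies $q(Z)\le(1-1/(20N))(|Z|-1)/2$.
Since
$$\frac{1-1/(20N)}{1-1/(50N)}\le 1-\frac{3}{100N}\le 1-\delta,$$
the multigraph $H[W]$ with the lists $L$ satisfies the assumptions of Theorem~\ref{thm-kahn} with $\nu=1/4$.
So it has a proper edge-coloring from these lists.
A link conflicts only with points of its two cells, and
hence this edge-coloring completes the coloring of the system.
This contradiction proves Theorem~\ref{thm-system} in both cases, and with it Theorem~\ref{thm-main}.

\end{document}
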